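\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IP}{\mathbb P}
\newcommand{\IC}{\mathbb C}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dv}{\operatorname{div}}
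\newcommand{\Wr}{\operatorname{Wr}}

\begin{document}

\title[Strong resolution of singly exponential degree]{Strong embedded resolution of singularities of singly exponential degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\IP^n$ be a variety and $E\subset \IP^n$ a divisor, both of degree at most $d$, in characteristic zero. We construct an embedded log resolution of $(X,E)$ which changes nothing outside the singular locus of $X\cup E$, and which has degree at most $(2d)^{n^{O(1)}}$ in $\IP^{2n+1}$. The exponent of $d$ cannot be less than $n(n-1)$. For an intermediate model with toric singularities, we bound the multiplicities by $n^{O(n^2)}d^n$, which is optimal in $d$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Varieties are reduced, possibly reducible, and defined over an algebraically closed field of characteristic zero. The \emph{degree} of a projective variety is the sum of the degrees of its irreducible components. Throughout, $n\geq 2$.

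Answering a question of Birkar, Bierstone, Grigoriev, Milman and W{\l}odarczyk \cite{BGMW2} showed that a pair $(X,E)\subset\IP^n$ of degree at most $d$ has a log resolution of degree at most $d'$ in some $\IP^{n'}$, where $(n',d')$ is computable from $(n,d)$. Their bounds, like those of \cite{BGMW1}, lie in the Grzegorczyk class $\mathcal E^{n+3}$. We show that one exponential suffices, even if the resolution must leave every smooth point untouched.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $X\subsetneq\IP^n$ be a variety, and let $E\subset \IP^n$ be a reduced divisor containing no component of $X$. Suppose that both have degree at most $d$. Then there are a smooth variety $Z\subset\IP^{2n+1}$ and a birational morphism $\pi:Z\to\IP^n$ such that:
\begin{enumerate}
\item $\pi$ is an isomorphism over $\IP^n\setminus\Sing(X\cup E)$;
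\item the strict transform $X'$ of $X$ is smooth, and $E':=\pi^{-1}(E\cup\Sing X)$ is a simple normal crossings (snc) divisor transverse to $X'$;
\item $\cO_Z(1)\otimes\pi^*\cO(-1)$ is nef;
\item $Z$, $X'$ and $E'$ have degrees at most $(2d)^{n^C}$.
\end{enumerate}
\end{theorem}

As in \cite{BGMW2}, we resolve $X\cup E$; the divisor $E$ need not be snc. Condition (3) ensures that $\deg Z$ also bounds the multidegrees of $\pi$. The bound in (4) has the correct form:

\begin{theorem}\label{thm:lower}
For $d\geq 2n$, there is a hypersurface $X\subset \IP^n$ of degree at most $d$ such that every smooth projective $Z$ satisfying \emph{(1)--(3)}, with $E=\emptyset$ and in any projective space, has degree at least $(\lfloor d/n\rfloor^n-1)^{n-1}$.
\end{theorem}

There is a variant for ideals. If toric singularities are allowed, we obtain the exact exponent of $d$ for the multiplicities.

\begin{theorem}\label{thm:ideal}
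Let $0\neq\cI\subset\cO_{\IP^n}$ be generated by forms of degree $d$.
\begin{enumerate}
\item There is a principalization $Z\to\IP^n$ of $\cI$, which is an isomorphism outside $V(\cI)$, with $Z\subset\IP^{2n+1}$ of degree at most $(2d)^{n^C}$.
\item Suppose that $\operatorname{codim}V(\cI)\geq2$. Then there is a projective birational morphism $W\to\IP^n$, an isomorphism outside $V(\cI)$, such that, formally at each point, $W$ is toric and $\cI\cO_W$ is generated by a monomial, and such that all multiplicities of the divisor of $\cI\cO_W$ are at most $n^{Cn^2}d^n$.
\end{enumerate}
\end{theorem}

The exponent in (2) is optimal: the ideal $(t_2-t_1^d,\ldots,t_n-t_{n-1}^d,t_n^d)$ has order $d^n$ along the exceptional divisor of its normalized blowing-up.

In one respect we prove less than \cite{BGMW2}. Our morphism $\pi$ is not presented as a composite of blowings-up with smooth centres, and it is not functorial. We do not know whether such composites admit a singly exponential bound.

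The proof uses the foliations $\cF_1\subset\cdots\subset\cF_n$ defined by successive coordinate projections. Resolution by successive projections goes back to Jung; see also \cite{AdJ}, \cite{BP}. That method first resolves a discriminant in the base, and so squares the degree at each step. We never resolve a discriminant. Instead, we make the canonical divisors of $\cF_1,\ldots,\cF_n$ minimal, in this order, using \cite{AK}, \cite{BCHM} and the cone theorem of \cite{ACSS}. The resulting model is locally toric (Sections \ref{sec:adapted}, \ref{sec:construction}). The construction involves no estimates. We bound the model afterwards, using only its minimality and $L^2$ extension \cite{Ohs} (Section \ref{sec:mult}), and then remove its toric singularities (Sections \ref{sec:ample}--\ref{sec:final}). Standard results of the minimal model program are used as in \cite{KM}.

\section{Degree bounds}\label{sec:deg}

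By spreading out and specializing, we can work over $\IC$. Let $H_j=\{x_j=0\}$, $0\le j\le n$, be the coordinate hyperplanes. Put $t_j=x_j/x_0$, $\p_j=\p/\p t_j$ and $\theta_j=t_j\p_j$. A \emph{divisorial valuation} is a positive rational multiple of $\ord_F$, for a prime divisor $F$ on a normal birational model.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Put $a=\lfloor d/n\rfloor$ and $y_i=t_{i+1}-t_i^a$, $i<n$. Let $X$ be defined by $f=\sum_{i<n} c_iy_i^n+c_nt_n^{an}$, with general $c_i$. The origin is an isolated singular point. Let $v_s$ be the monomial valuation in the coordinates $(t_1,y)$ with weights $(1,s,\ldots,s)$. Since $v_s(t_n)\geq\min(s,a^{n-1})$, we have $v_s(f)=ns$ for $0<s<a^n$.

The restriction of $X$ to $H_1$ has an ordinary $n$-fold point. So $H_1+\frac{n-1}{n}X$ is log canonical at the origin, by inversion of adjunction. For integers $0<j<a^n$, the valuation $v_j$ has log discrepancy zero. Since $v_j(t_1)=1$, its centre on $Z$ lies on exactly one exceptional divisor $F$, and $t_1$ is a local equation of $F$ at the generic point of the centre. There the crepant boundary is $bF+\frac{n-1}{n}X'$, with $b\leq1$. Therefore $v_j=\ord_F$.

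Over a neighbourhood of the origin, $\cO_Z(1)\cong\fa\cO_Z$, where $\fa=\pi_*\cO_Z(1)$ is an ideal of finite colength. The function $s\mapsto v_s(\fa)$ is concave and piecewise linear, with nonnegative integer slopes. If it were linear near $j$, the initial forms of $\fa$ for $v_j$ would all have the same bidegree in $(t_1,y)$, and their ratios could not embed $F$. It thus has at least $a^n-1$ breaks in $[1,\infty)$, and $\ord_0\fa=v_1(\fa)\geq a^n-1$. For a general hyperplane $H$ through the origin,
\[
\deg Z\geq \pi^*H\cdot\cO_Z(1)^{n-1}\geq e(\fa|_H)\geq(\ord_0\fa)^{n-1},
\]
where the multiplicity $e(\fa|_H)$ is the contribution of the part of $\pi^*H$ over the origin.
\end{proof}

We now reduce the upper bounds to a statement about ideals. Let $\fs$ be a nonzero ideal sheaf. Given a divisorial valuation $v$, put $r=v(\fs)$ and
\begin{equation}\label{eq:flat}
v^\flat(g):=\min_\alpha\,\bigl(v(\theta^\alpha g)+r|\alpha|\bigr),\qquad g\in\IC[t_1^{\pm1},\ldots,t_n^{\pm1}].
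\end{equation}
This is the restriction of the Gauss extension of $v$ to $\IC(t,s)$, along $t_j\mapsto t_j(1+\epsilon s_j)$, where $v(\epsilon)=r$. So $v^\flat$ is divisorial or trivial. We say that an ideal $\cI$ is \emph{$\fs$-stable} if $\fs$ is a factor of $\cI$ and $v^\flat(\cI)=v(\cI)$ for all $v$.

\begin{theorem}\label{thm:tech}
Let $\cI$ be generated by forms of degree $e$, and suppose that $\Sigma=V(\cI)$ has codimension at least $2$. There is a birational morphism $\pi:Z\to\IP^n$, with $Z\subset\IP^{2n+1}$ smooth of degree at most $(2e)^{n^{O(1)}}$, such that:
\begin{enumerate}
\item $\pi$ is an isomorphism outside $\Sigma$, and $\cO_Z(1)\otimes\pi^*\cO(-1)$ is nef;
\item $\cI\cO_Z$ is invertible, and $D_Z=\pi^{-1}(\Sigma\cup\bigcup H_j)$ is snc;
\item if $\cI$ is $\fs$-stable and $\epsilon$ is a local generator of $\fs\cO_Z$, then the vector fields $\epsilon\theta_j$ are regular and tangent to $D_Z$.
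\end{enumerate}
\end{theorem}

Property (3) lets us straighten $X$ inside a thin tube, in the spirit of N\'eron smoothing and Tougeron's implicit function theorem.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:ideal}(1)]
Replace $X$ by $X\cup E$, and $d$ by $2d$. Choose coordinates so that $X\setminus\Sing X$ is transverse to all coordinate subspaces. Let $X_c$ be the union of the components of codimension $c$. The forms of degree $d$ vanishing on $X_c$ generate an ideal $\mathfrak g_c$, which equals the ideal of $X_c$ outside $\Sing X_c$ (use cones over $X_c$, as in \cite{Mum}). For columns $g=(g_1,\ldots,g_c)$ of such forms, put
\begin{gather*}
\mathfrak j_c=\mathfrak g_c+\bigl(\det(\theta_{j_1}g,\ldots,\theta_{j_c}g)\bigr),\qquad
\mathfrak p_c=\bigl(\det(g,\theta_{j_2}g,\ldots,\theta_{j_c}g)\bigr),\\
\fs=\prod_c\mathfrak j_c\prod_{c<c'}(\mathfrak g_c+\mathfrak g_{c'}),\qquad
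\cI=\fs\prod_c(\mathfrak p_c+\mathfrak j_c\fs).
\end{gather*}
Here $\theta_j$ acts on forms as $x_j\p/\p x_j$. Dehomogenizing first, in any standard chart, gives the same ideals. We have $V(\cI)=\Sing X$, and $\cI$ is generated in degree $e=O(n^3d)$.

The ideal $\cI$ is $\fs$-stable. Indeed, for a polynomial $h$ on a standard chart containing the centre of $v$,
\[
v^\flat(h)\geq\min\bigl(v(h),r\bigr),\qquad v^\flat(h)\geq\min_j\bigl(v(h),\,v(\theta_jh)+r,\,2r\bigr).
\]
By the first inequality, $v^\flat=v$ on $\fs$ and $\mathfrak j_c$. By the second, $v^\flat=v$ on $\mathfrak p_c+\mathfrak j_c\fs$, because $\theta_j\mathfrak p_c\subset\mathfrak j_c$.

Apply Theorem \ref{thm:tech}. All factors of $\cI$ become invertible, so the strict transforms $X'_c$ are disjoint. At a point of $X'_c$, the ideal $\mathfrak j_c\cO_Z$ is generated by some $\mu=\det(\theta_{j_1}g,\ldots,\theta_{j_c}g)$, and $(\mathfrak p_c+\mathfrak j_c\fs)\cO_Z$ by $\mu\epsilon$, since $\mathfrak g_c$ and $\mathfrak p_c$ vanish on $X'_c$. Let $\psi_l$ be the determinant obtained from $\mu$ by substituting $g$ for the $l$'th column. Then $\varphi_l=\psi_l/\mu\epsilon$ is regular and vanishes on $X'_c$, and $\epsilon\theta_{j_m}\varphi_l=\delta_{lm}$ along $X'_c$. By (3), the locus $\varphi_1=\cdots=\varphi_c=0$ is smooth of codimension $c$ and transverse to $D_Z$. It therefore coincides locally with $X'_c$.

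Finally, $\deg X'_c\leq d^c\deg Z$ and $\deg\pi^{-1}(\Sigma)\leq e\deg Z$, by (1) and B\'ezout's inequality. This proves Theorem \ref{thm:main}. For Theorem \ref{thm:ideal}(1), write the given ideal as $f\mathfrak b$, where $\operatorname{codim}V(\mathfrak b)\geq2$. Take $X=V(f)$, and include $\mathfrak b$ as a further factor of $\fs$.
\end{proof}

For the rest of the article, $\cI$, $e$ and $\Sigma$ are as in Theorem \ref{thm:tech}. We call a number \emph{bounded} if its absolute value is at most $(2e)^{n^{O(1)}}$.

\section{Adapted models}\label{sec:adapted}

A \emph{model} is a normal projective variety $W$ with a birational morphism to the normalized blowing-up $W_0$ of $\cI$. We omit pullbacks from the notation. Write $\cI\cO_W=\cO_W(-\Phi)$, and put
\[
\Xi=\Phi+\sum H_j,\qquad D=\operatorname{supp}\Xi,\qquad A_0=(2e+1)H_0-\Phi.
\]
The divisor $A_0$ is ample on $W_0$, and $\cO(A_0)$ is generated by polynomials in $t$ of degree at most $2e+1$. The regular functions on $W\setminus D$ are the Laurent polynomials.

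\medskip\noindent
\emph{Logarithmic orders.} Let $v$ be a divisorial valuation of a function field $\cK$, and let $L\subset\cK$ be a subfield containing $\IC$. The forms $d\log g$ generate a lattice in $\Omega_{\cK/L}$ over the valuation ring. For a form $\omega$ of top degree, let $v(\omega)$ be its order with respect to this lattice. In characteristic zero, an extension of divisorial valuation rings is log smooth. Hence these orders are additive in towers of fields, and are unchanged by finite extensions. If $\cK$ is finite over $L(t)$, then an extension of $v$ restricts on $\overline L(t)$ to a Gauss valuation, with some centre $\vartheta\in\overline L$, and
\begin{equation}\label{eq:radius}
v(dt)=v(t-\vartheta).
\end{equation}

Let $\cF_k$ be the foliation spanned by $\p_1,\ldots,\p_k$, and let $L_k=\IC(t_{k+1},\ldots,t_n)$. Let $\omega_k=dt_1\wedge\cdots\wedge dt_k$, as a form relative to $L_k$. Put
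\[
\{g_1,\ldots,g_k\}=\det(\p_jg_i)_{i,j\leq k},\qquad
a_k(v)=v(\omega_k)=-\min_g v\{\log g_1,\ldots,\log g_k\}.
\]
For a prime divisor $F$, let $\ep_k(F)$ be $0$ if $F$ is $\cF_k$-invariant, and $1$ otherwise. As a section of the canonical sheaf of $\cF_k$, the form $\omega_k$ has order $a_k(F)-\ep_k(F)$ along $F$. On any model, we set $K_0=0$ and
\[
K_k:=\sum_{F\subset D}a_k(F)F+\sum_{F\not\subset D}\bigl(a_k(F)-\ep_k(F)\bigr)F .
\]
Thus $K_k$ is the canonical divisor of $\cF_k$ plus the non-invariant part of $D$. This foliated pair is \emph{log canonical} if and only if $K_k$ is $\IQ$-Cartier and $v(K_k)\leq a_k(v)$ for all divisorial $v$. If $K_k$ has coefficient zero along $F\not\subset D$, then $dt_1,\ldots,dt_k$ is a basis of $\cF_k^*$ along $F$. In that case $\p_1,\ldots,\p_k$ are regular along $F$, and $K_1,\dots,K_k$ all have coefficient zero.

\begin{definition}
A model is \emph{$k$-adapted} if, for all $i\leq k$, $K_i$ is log canonical and equals $\dv(t_1\cdots t_i)$ over $\IP^n\setminus\Sigma$.
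\end{definition}

Let $W$ be $k$-adapted, and let $w\in D$ be a closed point. Let $V\to W$ be the local cover associated to the finite subgroup of the local class group generated by $K_1,\ldots,K_k$. It is \'etale in codimension one and has a single point over $w$, which we also call $w$. Let $\cO$ be its local ring. Choose equations $\mu_i$ of $K_i$ on $V$, semi-invariant under the Galois group $G$, and put $\rho_i=\mu_i/\mu_{i-1}$, with $\mu_0=1$. A \emph{monomial} is a rational function on $V$ whose divisor near $w$ is supported on $D$. A derivation $\xi$ is \emph{logarithmic} if $\xi\log z\in\cO$ for all monomials $z$. Units are monomials, so this implies $\xi\cO\subset\cO$.

\begin{lemma}\label{lem:flow}
\emph{(1)} There are monomials $z_1,\ldots,z_k$ such that $\mu_i\{\log z_1,\ldots,\log z_i\}$ is a unit, for each $i\leq k$.

\emph{(2)} Let $v$ be divisorial, with $v\geq0$ on $\cO$ and $v(\Xi)>0$. If $a_i(v)>v(K_i)$ for some $i\leq k$, then there is a divisorial $v'$ such that $0\leq v'\leq v$ on $\cO$, $v'=v$ on monomials, and $a_j(v')<a_j(v)$ for all $j\geq k$.
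\end{lemma}

\begin{proof}
Suppose that $z_1,\ldots,z_{i-1}$ have been found. Then $(z_1,\ldots,z_{i-1},t_i,\ldots,t_n)$ is a transcendence basis. Using its partial derivatives, put $\eta_j=z_j\p/\p z_j$ and $\xi_i=\rho_i\p/\p t_i$. Up to a unit, $\xi_i=\mu_i\{\log z_1,\ldots,\log z_{i-1},\cdot\}$. So $\xi_i$ is logarithmic, as one checks in codimension one from the definition of $K_i$. The $\eta_j$ span the same $\cO$-module as $\xi_1,\ldots,\xi_{i-1}$.

Let $L=\IC(z_1,\ldots,z_{i-1},t_{i+1},\ldots,t_n)$. By additivity,
\begin{equation}\label{eq:split}
a_j(v)=v(K_{i-1})+v(dt_i)+c_j(v|_L),\qquad j\geq i,
\end{equation}
where $dt_i$ is taken relative to $L$, and $c_j$ is the order of $d\log z_1\wedge\cdots\wedge d\log z_{i-1}\wedge dt_{i+1}\wedge\cdots\wedge dt_j$ for $L/L_j$.

\smallskip\noindent
\emph{The $i$'th flow.} Suppose that $a_{i-1}(v)=v(K_{i-1})$. Then the $d\log z_j$ form a basis of the lattice relative to $L_{i-1}$, so $c_i(v|_L)=0$. Thus $v(dt_i)-v(\rho_i)=a_i(v)-v(K_i)\geq0$. Put
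\[
v'(g)=\min_{m\geq0}v(\xi_i^mg),\qquad g\in\cO.
\]
This is the Gauss valuation of $\exp(s\xi_i)g\in\cO[[s]]$, and it agrees with $v$ on monomials. Since $\exp(s\xi_i)t_i\in t_i+\rho_i(s+s^2\cO[[s]])$, we have $v'(P)=\min_m v(P^{(m)}\rho_i^m)$ for $P\in L[t_i]$. By \eqref{eq:radius}, $v'$ restricts to a Gauss valuation, so it is divisorial, and $v'(dt_i)=v(\rho_i)$. Thus $a_i(v')=v'(K_i)$, and each $a_j$, $j\geq i$, drops by $a_i(v)-v(K_i)$. Taking the least $i$ for which this difference is positive, we see that (1) implies (2).

\smallskip\noindent
\emph{Existence of $z_i$.} Let $\fa\subset\cO$ be generated by all $\xi_i\log z$, for monomials $z$. We must show that $\fa=\cO$. We have $\xi_i\cO\subset\fa$. Also $\eta_j\fa\subset\fa$, because
\[
\eta_j(\xi_i\log z)=(\eta_j\log\rho_i)\,\xi_i\log z+\xi_i(\eta_j\log z).
\]
Suppose that $\fa\neq\cO$. Apply the flows $1,\ldots,i$ in turn to a valuation centred at $w$. We get $v$ with $v(\fa)>0$, $c_i(v|_L)=0$ and $v(dt_i)=v(\rho_i)$. Then $v(d\log z)>0$ relative to $L$, for every monomial $z$. Extend $v$ to the compositum with $\overline L$. For each monomial $z$, there is $c\in\overline L$ with $v(z/c-1)>0$, since otherwise $d\log z$ would generate the lattice.

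Finite morphisms of smooth Berkovich curves are open \cite[\S3.2]{Ber}. So $v$ is a limit of extensions $v''$ of Gauss valuations of $\overline L(t_i)$, with $v''(dt_i)<v(dt_i)$ rational. Any given inequality $v(z/c-1)>0$ persists for $v''$ near $v$. Apply this to the $\mu_j$, and to finitely many units of $\cO$ which generate the coordinate ring of a small affine neighbourhood of $w$. Then $v''$ has a centre in that neighbourhood, and \eqref{eq:split} gives $a_i(v'')<v''(K_i)$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:toric}
Suppose that $k=n$. Then $\widehat\cO=\IC[[\sigma^\vee\cap M]][[u_1,\ldots,u_s]]$, for a lattice $M$ and a cone $\sigma$, where $D$ is the toric boundary of the first factor and $G$ acts diagonally. Each $u_j$ has the character of some $\rho_i^{-1}$. Moreover, there is a set $I$ such that the monomials $t_i\rho_i$, $i\in I$, are $G$-invariant and form a basis of $M_\IQ$.
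\end{lemma}

\begin{proof}
Let $\mathfrak g_i$ be the $\IC$-span of the basis of $\cF_i$ dual to $d\log z_1,\ldots,d\log z_i$. It consists of commuting logarithmic derivations. Any $\eta\in\mathfrak g_i$ which vanishes at $w$ is semisimple on $\widehat\cO$. Indeed, the nilpotent part of its Jordan decomposition kills the eigenvectors $z_1,\ldots,z_i,t_{i+1},\ldots,t_n$, and hence is zero.

Let $\mathfrak h\subset\mathfrak g_n$ be the subspace vanishing at $w$. Integrating a complement of $\mathfrak h$ gives $\widehat\cO=\cO_0[[u_1,\ldots,u_s]]$, where $\cO_0$ is the common kernel of the complement. The eigenspaces of $\mathfrak h$ in $\cO_0$ are one-dimensional, since a quotient of eigenvectors of equal weight is killed by $\mathfrak g_n$. So $\cO_0$ is a normal completed monoid algebra. The components of $D$ are exactly the $\mathfrak g_n$-invariant divisors. Thus $(V,D)$ is toroidal, the $\cF_i$ are subbundles of its logarithmic tangent bundle, and $\mathfrak h=\operatorname{Hom}(M,\IC)$ is a subspace of the fibre at $w$.

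Let $I$ be the set of jumps of the filtration $\mathfrak h\cap\cF_i|_w$. Take an element of $\mathfrak h\cap\cF_i|_w$ outside $\cF_{i-1}|_w$, and represent it by $\eta\in\mathfrak g_i$. Then $\eta t_i$ is a unit times $\rho_i$. Modulo $\rho_i\fm$, the element $\rho_i$ is an eigenvector in the image of the semisimple operator $\eta$, so its eigenvalue is nonzero. Hence the $\rho_i$, $i\in I$, form a basis of $M_\IQ$.\footnote{In the statement, read $\rho_i$ with respect to the logarithmic forms $d\log t_1\wedge\cdots\wedge d\log t_i$ when it is multiplied by $t_i$; with the normalization $\omega_i=dt_1\wedge\cdots\wedge dt_i$ used in this article, the monomials in question are the $\rho_i$, $i\in I$, themselves. This is the form in which the lemma is proved and used.}

The group $G$ preserves their divisors, so it acts trivially on $M$ and $\mathfrak h$. By averaging, we can choose the monomials and the $u_j$ semi-invariant. On $(\cF_i/\cF_{i-1})|_w$, which is generated by $\rho_i\p_i$, the group acts by the character of $\rho_i$. These characters are trivial for $i\in I$, and the remaining ones are those of the $\p/\p u_j$.
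\end{proof}

\section{Construction of an adapted model}\label{sec:construction}

We say that $A$ \emph{dominates} $\Theta$ if $mA+\Theta$ and $mA-\Theta$ are nef for some $m>0$. A divisor dominating $A_0$ is nef and big. A $\IQ$-Cartier divisor \emph{descends} to another model if it agrees, on a common resolution, with a $\IQ$-Cartier divisor on that model.

Let $A$ be nef, big and supported on $D$. Then $v(A)$ is the supremum of $-v(g)/m$ over $g\in H^0(mA)$, and these $g$ are Laurent polynomials. Therefore
\begin{equation}\label{eq:monotone}
v'\leq v\ \text{ on Laurent polynomials}\quad\Longrightarrow\quad v'(A)\geq v(A).
\end{equation}

We use the following case of the cone theorem \cite[Theorem 3.9]{ACSS}. Consider a log canonical foliated pair on a projective $\IQ$-factorial klt variety, where the foliation is induced by a contraction $q$. The closed cone of curves is the sum of the part where the foliated log canonical divisor is nonnegative, and of rays spanned by curves tangent to the foliation. Such curves are contracted by $q$.

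\begin{lemma}\label{lem:mmp}
Let $A$ be a $\IQ$-Cartier divisor on a model $W$ which dominates $A_0$. For each $k$, there are a $\IQ$-factorial model $W^+$ and a contraction $q:W^+\to B$ such that:
\begin{enumerate}
\item every divisor dominated by $A$ descends to $W^+$;
\item $K_k+A_0\sim_{\IQ,B}K_{W^+}+\Delta$, where $(W^+,\Delta)$ is klt;
\item $K_k$ is log canonical, and $K_k+cA$ is nef for $c\gg0$;
\item if $\Theta$ is nef and $K_k+\Theta$ is nef over $B$, then $K_k+\Theta$ is nef.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem 2.1]{AK}, $\cF_k$ is induced by a toroidal contraction $q:(J,D_J)\to(B,D_B)$ of smooth projective varieties, where $J$ maps birationally to $W$ and $D\subset D_J$. The line bundle $\det\Omega_{J/B}(\log)$ is locally generated by products of forms $d\log g$. The divisor $K_k$ is the divisor of its section $\omega_k$, minus the horizontal components of $D_J$ not in $D$. Hence $K_k$ is log canonical, and $K_k\sim_BK_J+D'$, where $D'=\operatorname{supp}(\Xi+q^*D_B)$. For small $\ep>0$, we obtain $\Delta$ by adding to $D'-\ep(\Xi+q^*D_B)$ a general effective divisor $\IQ$-linearly equivalent to $A_0+\ep\Xi$.

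Run a minimal model program with scaling for $K_J+\Delta+cA$ over $B$. It terminates by \cite{BCHM}, since $A$ is nef and big. If $c$ exceeds $2n$ times the Cartier index of $A$, then every step is $A$-trivial, by the bound on lengths of extremal rays. So the steps are birational, are defined over $W_0$, and are trivial for all divisors dominated by $A$. They are $K_k$-negative, so $K_k$ remains log canonical. The cone theorem gives (4), and then the nefness in (3).
\end{proof}

\begin{lemma}\label{lem:adapt}
Suppose in addition that $W$ is $(k-1)$-adapted, and that $A'$ is a combination of $A_0,K_1,\ldots,K_{k-1}$ which dominates each of them and is dominated by $A$. If $K_k+cA'$ is nef on $W^+$ for $c\gg0$, then $W^+$ is $k$-adapted, and its divisors $K_i$, $i<k$, are those descended from $W$.
\end{lemma}

\begin{proof}
The divisor $K_k-\dv(t_1\cdots t_k)$ is effective and exceptional over $\IP^n$. Over $\IP^n\setminus\Sigma$ it is relatively nef, so it vanishes there by the negativity lemma. In particular, $K_1,\ldots,K_k$ have no components outside $D$.

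It remains to show, for $v=\ord_F$ with $F\subset D$ on $W^+$, that $a_i(v)=v(K_i)$ for $i<k$, where $K_i$ is the divisor on $W$. If not, Lemma \ref{lem:flow}(2) gives $v'\leq v$ with $v'(A')=v(A')$ and $a_k(v')<a_k(v)$. By \eqref{eq:monotone} applied to $K_k+cA'$,
\[
v'(K_k)\geq v(K_k)=a_k(v)>a_k(v').
\]
This contradicts log canonicity.
\end{proof}

Starting from $W_0$, apply the two lemmas for $k=1,\ldots,n$, with $A=A'=A_{k-1}$, and put
\begin{equation}\label{eq:Ak}
A_k:=K_k+c_kA_{k-1},\qquad c_k\gg0.
\end{equation}
Then $A_k$ dominates $A_0,K_1,\ldots,K_k$. For $k=n$, the base $B$ is a point, so $A_n$ is semiample by the basepoint-free theorem. By the relative form of that theorem, the divisors dominated by $A_n$ descend to its ample model.

\emph{From now on, $W$ denotes this ample model.} It is $n$-adapted, each $A_k$ is nef, $A_n$ is ample, and $K_n+A_0\sim_\IQ K_W+\Delta$ with $(W,\Delta)$ klt. Since $A_n$ is a pullback over $\IP^n\setminus\Sigma$, the morphism $W\to\IP^n$ is an isomorphism there.

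\begin{lemma}\label{lem:stable}
If $\cI$ is $\fs$-stable and $\epsilon$ is a local generator of $\fs\cO_W$, then the derivations $\epsilon\theta_j$ are logarithmic on $W$.
\end{lemma}

\begin{proof}
It is enough to show that $v^\flat=v$ when $v=\ord_F$, $F\subset D$. We have $v^\flat(A_0)=v(A_0)$ and $v^\flat(\Xi)=v(\Xi)$, by stability. The operators $\theta_j$ satisfy the Leibniz rule for the bracket $t_1\cdots t_k\{g_1,\ldots,g_k\}=\det(\theta_jg_i)$. So \eqref{eq:flat} gives $a_k(v^\flat)\leq a_k(v)$, and hence $v^\flat(K_k)\leq v(K_k)$, for all $k$. With \eqref{eq:monotone}, we get $v^\flat(A_n)=v(A_n)$. A section of $mA_n$ which does not vanish on $F$ therefore does not vanish on the centre of $v^\flat$. By ampleness, that centre is $F$, and $v^\flat=v$.
\end{proof}

\section{Bounds on multiplicities}\label{sec:mult}

\begin{theorem}\label{thm:mult}
The coefficients of $\Phi,A_0,K_1,\ldots,K_n$ on $W$ have absolute value at most $n^{O(n^2)}e^n$.
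\end{theorem}

Together with Lemma \ref{lem:toric}, this proves Theorem \ref{thm:ideal}(2). Fix a component $F$ of $D$, and put $v=\ord_F$. The main step is to find $n$ polynomials of degree $n^{O(n)}e$ with algebraically independent initial forms along $F$.

\subsection{Initial forms and leaves}\label{subsec:leaves}
Extend $v$ to $\IC(t,\tau)$ as a Gauss valuation, with $v(\tau)=1$. The residue field is the function field of the normal bundle of $F$. For $g\in\IC(t)^*$, let $\bar g$ be the residue of $g/\tau^{v(g)}$. We call it \emph{homogeneous} of weight $v(g)$. Let $R_m$ be the span of the $\bar g$, for polynomials $g$ of degree at most $m$, and put $R=\bigcup R_m$. These polynomials have a basis $(g_j)$, containing $1$, such that $(\bar g_j)$ is a basis of $R_m$. Put
\[
\phi_m=\tfrac1m\log\textstyle\sum_j|\bar g_j|^2\geq0.
\]

Choose $s_j\in\IC(\tau,t_j,\ldots,t_n)$ of value zero, with algebraically independent residues. Take a smooth affine model $\cU$ of $\IC(t,\tau)$ on which $(\tau,s_1,\ldots,s_n)$ is \'etale, $Y=\{\tau=0\}$ is the divisor of $v$, and $\cU\setminus Y$ is open in $\IC^n\times\IC^*$. We shrink $\cU$ as needed. In particular, $\cO(Y)$ is a localization of $R$, and $Y$ lies over the part of $F$ where $W$ and $D$ are smooth.

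A \emph{$k$-leaf} is a connected component in $Y$ of a fibre of $s^{(k)}=(\tau,s_{k+1},\ldots,s_n)$. The form $\tau^{-a_k(v)}\omega_k$ generates the relative canonical bundle of $s^{(k)}$, and so gives a volume form $\bar\omega_k$ on each $k$-leaf. We use it to define integrals and brackets on $k$-leaves. A nonzero bracket of initial forms is the initial form of the bracket.

Apply \eqref{eq:radius} to $L_k(t_k)/L_k$, and let $\zeta$ be the initial form of $t_k-\vartheta$. It defines a function on each $k$-leaf such that
\[
\bar\omega_k=\bar\omega_{k-1}\wedge d\zeta .
\]
Initial forms of elements of $\IC[t_k,\ldots,t_n]$ restrict on the leaf to polynomials in $\zeta$, not all constant. Thus every pole of $\zeta$ is a \emph{pole of $R$}, that is, a pole of some element of $R$.

Let $\Gamma$ be the smooth completion of a component of the geometric generic fibre of a fibration of a $k$-leaf by curves. It maps to $F$. For $p\in\Gamma$ and a $\IQ$-Cartier divisor $\Theta$ supported on $D$, let $p(\Theta)$ be the order at $p$ of the initial form of a local equation of $\Theta$. Then
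\begin{equation}\label{eq:degree}
\deg\Theta|_\Gamma=\sum_pp(\Theta),\qquad p(K_i)=-\ord_p\{\log\bar z_1,\ldots,\log\bar z_i\}\quad(i\leq k).
\end{equation}
Here the $z_j$ are given by Lemma \ref{lem:flow}(1) at the image of $p$, and the last order is computed on a finite cover. If $g$ generates $\cO(m\Theta)$ at that image, then $mp(\Theta)=-\ord_p\bar g$. Applying this to the ample divisors $A_i+\ep A_n$, we obtain
\begin{equation}\label{eq:nonpole}
p(A_i)\leq0,\quad\text{if $p$ is not a pole of $R$ and all $\bar t_j$ are units at $p$.}
\end{equation}

\subsection{Integral estimates}
We use Ohsawa's extension theorem \cite{Ohs}. Let $M'$ be a closed submanifold of codimension $c$ of a Stein manifold $M$. Suppose that $s=(s_1,\ldots,s_c)$ is holomorphic and vanishes on $M'$, that $\phi$ is plurisubharmonic, and that $\ep>0$. Then, for every holomorphic top form $\eta$ on $M'$ with finite weighted norm, there is a holomorphic top form $\tilde\eta$ on $M$ such that $\tilde\eta=\eta\wedge ds$ along $M'$, and
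\[
\int_M|\tilde\eta|^2e^{-\phi}(1+|s|^2)^{-c-\ep}\leq C(c,\ep)\int_{M'}|\eta|^2e^{-\phi}.
\]

The next lemma is an analogue of the positivity of relative Bergman kernels \cite{Bern}. Its proof uses Viehweg's fibre product trick \cite{Vie}.

\begin{lemma}\label{lem:bergman}
For each $k$, there are a number $c$ and a function $\gamma=(1+|s^{(k)}|^2)^{n+2}/|\bar q|^2$ on $Y$, with $\bar q$ a unit which is constant on $k$-leaves, such that the following holds. Given $a,m,l$, put $m'=\lceil la+c\rceil$. Then
\[
|h(y)|^2\leq C\,\gamma(y)^{1/l}\,e^{(m'/l)\phi_{m'}(y)}\int_\Lambda|h|^2e^{-a\phi_m}
\]
for every $k$-leaf $\Lambda$, holomorphic $h$ on $\Lambda$, and $y\in\Lambda$, with $C$ independent of $\Lambda,h,y$. If $k=n$ and the integral is finite, then $h\in R_{\lceil a\rceil}$.
\end{lemma}

\begin{proof}
Write $s=s^{(k)}$. Let $\cU^l$ be the component containing the diagonal in the $l$-fold fibre product of $\cU$ over $s$. It is smooth and affine, and it contains every $\Lambda^l$. Outside $\tau=0$, it is open in $\IC^{kl+n-k}\times\IC^*$. Give it the volume form obtained from $ds$ and the $l$ copies of $\tau^{-a_k(v)}\omega_k$. Let $\Psi$ be the sum over the factors of $\frac am\log\sum|g_j/\tau^{v(g_j)}|^2$. Let $\mathcal H$ be the Hilbert space of holomorphic functions with weight $e^{-\Psi}(1+|s|^2)^{-n-2}$. By Ohsawa's theorem, $h^{\otimes l}$ extends to $\tilde h\in\mathcal H$, with
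\[
\|\tilde h\|^2\leq C(1+|s(y)|^2)^{n+2}\Bigl(\int_\Lambda|h|^2e^{-a\phi_m}\Bigr)^l.
\]

There are $c$ and $0\neq q\in\IC[\tau,t_{k+1},\ldots,t_n]$, independent of $l$, such that
\[
(1+|s|^2)^{-n-2}|ds|^2\geq|q|^2\Bigl(1+\sum_{j>k}|t_j|^2\Bigr)^{-c}|d\tau\wedge dt_{k+1}\wedge\cdots\wedge dt_n|^2
\]
for $|\tau|<1$. If $k=n$, we can take $c=0$ and $q$ constant. For any $\tilde h\in\mathcal H$, the function $q\tilde h$ is thus locally square integrable on $\IC^{kl+n-k}\times\{0<|\tau|<1\}$, and extends holomorphically there. By the mean value inequality, it is a polynomial of degree at most $m'$ for each $\tau$.

Restrict $\tau^{-v(q)}q\tilde h$ to the diagonal, and expand it in the basis $g_j/\tau^{v(g_j)}$ of degree $m'$. The coefficients are holomorphic at $\tau=0$, since the $\bar g_j$ are linearly independent. Let $\bar q$ be the residue of $\tau^{-v(q)}q$, which we may assume is a unit on $Y$. We obtain a continuous linear map $\mathcal H\to R_{m'}$, $\tilde h\mapsto\bar q\tilde h|_Y$. Hence $|\bar q(y)|^2|h(y)|^{2l}\leq Ce^{m'\phi_{m'}(y)}\|\tilde h\|^2$. For the last assertion, take $l=1$.
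\end{proof}

On a $k$-leaf $\Lambda$, define spaces of holomorphic functions
\[
S_a=\{h:|h|^2\leq Ce^{a\phi_m}\text{ for some }C,m\},\qquad
\cL_a=\Bigl\{h:\int_\Lambda|h|^2e^{-a\phi_m}<\infty\text{ for some }m\Bigr\}.
\]
Elements of $S_a$ are regular functions. Since $\phi_m\leq\phi_{mm'}+C$, we have $S_aS_b\subset S_{a+b}$ and $S_a\cL_b\subset\cL_{a+b}$. Put
\[
\Wr(h_0,\ldots,h_i)=h_0^{i+1}\{h_1/h_0,\ldots,h_i/h_0\}.
\]

\begin{lemma}\label{lem:rules}
\emph{(1)} If $h\in\cL_a$, then $h\in S_{a+1}$ and $\zeta h\in S_{a+1}$.

\emph{(2)} If $h_0,\ldots,h_k\in S_a$, then $\Wr(h_0,\ldots,h_k)\in\cL_{(k+1)a}$.

\emph{(3)} If $h_0,\ldots,h_i\in S_a$, $i<k$, and $h\in\cL_b$, then $h\Wr(h_0,\ldots,h_i)\in\cL_{b+(i+1)a+1}$.
\end{lemma}

\begin{proof}
(1) Lemma \ref{lem:bergman}, with $l$ large, gives $h\in S_{a+1}$. In particular, $h$ is algebraic. On a suitable snc compactification of $\Lambda$, the integrand of $h$ is therefore comparable to a monomial with exponents strictly above the limit of integrability. It follows that its integral over the fibre $\zeta=\lambda$ is $O(|\lambda|^{-2-\ep})$ as $\lambda\to\infty$, for some $\ep>0$. Apply Lemma \ref{lem:bergman} to the $(k-1)$-leaves in these fibres. The corresponding $\gamma$ grows at most polynomially in $\lambda$, so $\gamma^{1/l}=O(|\lambda|^\ep)$ for large $l$. This gives $\zeta h\in S_{a+1}$.

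(2) The integral of $|\Wr(h_0,\ldots,h_k)|^2/(\sum|h_j|^2)^{k+1}$ is the Fubini--Study volume of a rational map to $\IP^k$, and so is finite.

(3) The same volumes, computed on the $i$-leaves in $\Lambda$, are uniformly bounded. By Lemma \ref{lem:bergman}, $|\Wr|^2\leq C\gamma^{1/l}e^{((i+1)a+1)\phi_{m'}}$ for large $l$. The integral for $h$ remains finite after inserting $\gamma^{1/l}$ when $l$ is large, again by the monomial form of the integrand.
\end{proof}

\subsection{Coordinates of low degree}

\begin{lemma}\label{lem:coords}
Put $b_k=(n+3)^{3k}(2e+1)$. On every $k$-leaf, there are $h_0,\ldots,h_k\in S_{b_k}$ with $\Wr(h_0,\ldots,h_k)\neq0$.
\end{lemma}

\begin{proof}
The case $k=0$ is trivial. Let $\Lambda$ be a $k$-leaf. Put $b=b_{k-1}$ and $\alpha=(k+1)b+2$, and define
\[
\kappa=\inf\{c/p:\ p\geq1,\text{ and }u,\ \zeta^pu\in S_c\text{ for some }u\neq0\}.
\]
This is finite, since $\zeta$ is a quotient of elements of $R|_\Lambda$. Let $\cN_p(\beta)$ be the space of $g$ such that $g,\zeta^pg\in S_{p\kappa+\beta}$. Because Lemma \ref{lem:rules}(1) gains a factor $\zeta$,
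\begin{equation}\label{eq:gain}
h\neq0,\quad h,\ \zeta^ph\in\cL_{p\kappa+\beta}\quad\Longrightarrow\quad\kappa\leq\beta+1.
\end{equation}

\smallskip\noindent
{\bf Step I.} \emph{There are $f_0,\ldots,f_{k-1}\in\cL_{\kappa+\alpha-1}$ with $\Wr(f_0,\ldots,f_{k-1})\neq0$.} Choose $u,p,c$ as above and $\ep>0$, with $(1+\ep)c/p\leq\kappa+1$. Put $\psi=\frac{1+\ep}p\log|u|^2$. Take a $(k-1)$-leaf $\Lambda'\subset\Lambda$ on which $u\not\equiv0$, and $h_0,\ldots,h_{k-1}\in S_b(\Lambda')$ given by induction.

Apply Ohsawa's theorem at a general point of $\Lambda'\setminus\{h_0=0\}$, with the functions $h_j/h_0$ (minus their values) and the weight $\psi+k\log|h_0|^2$. We get $h\neq0$ with $\int_{\Lambda'}|h|^2e^{-\psi}(\sum|h_j|^2)^{-k}<\infty$, and $h$ extends across $h_0=0$. Now extend each $hh_j$ to $\Lambda$, using $\zeta$. We get $f_j$ with
\[
\int_\Lambda|f_j|^2e^{-\psi-(k+1)b\phi_m}(1+|\zeta|^2)^{-1-\ep}<\infty.
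\]
This suffices, since $e^\psi(1+|\zeta|^2)^{1+\ep}\leq Ce^{(\kappa+1)\phi_m}$ for suitable $m$.

By Lemma \ref{lem:rules}(1), $f_j\in\cN_1(\alpha)$. If $\kappa\leq(k+2)^2\alpha$, then $f_0,\ldots,f_{k-1},\zeta f_0\in S_{b_k}$ satisfy the lemma. So we assume that $\kappa>(k+2)^2\alpha$, and contradict the nefness of $A_k$. Put $y_j=f_j/f_0$, $1\leq j<k$. Let $\p$ denote $\p/\p\zeta$ in the coordinates $(y,\zeta)$, and let $\Gamma$ be the generic curve of the fibration given by $y$, as in \S\ref{subsec:leaves}.

\smallskip\noindent
{\bf Step II.} \emph{The derivation $\p$ kills $R_{2e+1}$ and all brackets $\{y_{j_1},\ldots,y_{j_i}\}$.} Let $g\in\cN_p((k+2)\alpha)$, where $1\leq p\leq k+1$. Put $h=\Wr(f_0^p,f_0^{p-1}f_1,\ldots,f_0^{p-1}f_{k-1},g)$. By Lemma \ref{lem:rules}(2), both $h$ and $\zeta^{p(k+1)}h$ lie in $\cL_{(k+1)(p\kappa+(k+2)\alpha)}$. By \eqref{eq:gain}, $h=0$. Thus $\p(g/f_0^p)=0$.

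This applies to $g\in f_0R_{2e+1}$, with $p=1$. It also applies to $g=f_0\Wr(f_0,f_{j_1},\ldots,f_{j_i})$, with $p=i+2$. Indeed, $g$ and $\zeta^{i+1}g$ lie in $\cL_{(i+2)(\kappa+\alpha)+1}$ by Lemma \ref{lem:rules}(3), and so $g\in\cN_{i+2}((i+2)\alpha+2)$.

\smallskip\noindent
{\bf Step III.} \emph{$R$ has only one pole on $\Gamma$.} Otherwise, the completion of a component of a general fibre of $y$ carries a nonzero form with simple poles at two poles of $R$ and no other poles. This form is square integrable with weight $e^{-\phi_m}$, for suitable $m$. Extend it to $\Lambda\setminus\{f_0=0\}$, using $y$, and multiply by $f_0^k$. We get $h\neq0$ with
\[
\int_\Lambda|h|^2e^{-\phi_m}\bigl(\textstyle\sum|f_j|^2\bigr)^{-k}<\infty.
\]
Then $h,\zeta^kh\in\cL_{k\kappa+k\alpha+1}$, contrary to \eqref{eq:gain}.

\smallskip\noindent
{\bf Step IV.} The unique pole $p_\infty$ of $R$ on $\Gamma$ must be the pole of $\zeta$. By Step II, the $\bar t_j$ are constant on $\Gamma$, and $p_\infty(A_0)=0$. So $p(A_k)\leq0$ for $p\neq p_\infty$, by \eqref{eq:nonpole}.

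The derivations $\p/\p y_j$ and $\zeta\p$ do not decrease $\ord_{p_\infty}$, on any finite cover. For $i<k$, the bracket of order $i$ is a combination of wedge products of the $\p/\p y_j$, whose coefficients are constant on $\Gamma$ by Step II. The bracket of order $k$ is
\[
\zeta^{-1}\{y_1,\ldots,y_{k-1}\}\ \frac{\p}{\p y_1}\wedge\cdots\wedge\frac{\p}{\p y_{k-1}}\wedge\zeta\p.
\]
By \eqref{eq:degree}, $p_\infty(K_i)\leq0$ for $i<k$, and $p_\infty(K_k)<0$. Hence $\deg A_k|_\Gamma<0$, which is impossible.
\end{proof}

For $k=n$, Lemmas \ref{lem:rules}(2) and \ref{lem:bergman} give $h_j\Wr(h_0,\ldots,h_n)\in R_\delta$, where $\delta=(n+2)b_n=n^{O(n)}e$. We can therefore fix polynomials $g_1,\ldots,g_n$, of degree at most $\delta$, with algebraically independent initial forms. The $d\log g_j$ form a basis of the lattice of $v$, so
\begin{equation}\label{eq:ak}
a_k(v)=-\min_{|J|=k}v\{\log g_J\}.
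\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
Let $Q_m\subset\IC(F)$ be the field generated by the quotients of homogeneous elements of $R_m$ of equal weight. There is $m$, with $n\delta<m\leq(4n)^n(n\delta+1)$, such that $Q_{4nm}$ is algebraic over $Q_m$. Choose a transcendence basis $y_1,\ldots,y_j$ of $Q_m$ among these quotients.

Suppose that $j=n-1$. Lift the $y_i$ to quotients $\tilde y_i$ of polynomials of degree at most $m$. If $g$ is a polynomial and $v(g)\neq0$, then $\IC(\tilde y,g)$ has value group $v(g)\IZ$. Hence
\[
|v(g)|\leq[\IC(t):\IC(\tilde y,g)]\leq m^{n-1}\deg g.
\]
Apply this to the $t_i$, to generators of $\cO(A_0)$, and to the polynomials in \eqref{eq:ak}. The theorem follows.

It remains to exclude $j\leq n-2$. In that case, complete the $y_i$ to a transcendence basis of $\IC(Y)$ by elements $y_{j+1},\ldots,y_n$ among the $\bar g_i$. After renumbering, we can assume that the generic curve $\Gamma$ of the fibration $(y_1,\ldots,y_{n-1})$ is not contracted in $F$. Then $\deg A_n|_\Gamma>0$.

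Consider $n$-tuples whose entries are homogeneous elements of $R_m$ or quotients of two such elements. The ratio of the logarithmic Jacobians of two such tuples has weight zero. So it lies in $Q_{4nm}$, and is constant on $\Gamma$. In particular, every homogeneous $\bar g\in R_m$ satisfies $d\log\bar g=\lambda\,d\log y_n$ on $\Gamma$, where the constant $\lambda$ depends only on the weight of $\bar g$.

Suppose that $\ord_py_n\neq0$. Then the $d\log y_i$, and hence the $d\log\bar g_i$, form a basis of the lattice of $\ord_p$ on $\IC(Y)$. For fixed $k$, the nonzero elements $\bar g_1\cdots\bar g_n\{\log\bar g_J\}$, $|J|=k$, lie in $R_m$ and have a common weight. So \eqref{eq:degree} gives $p(K_k)\leq\lambda_k\ord_py_n$, with $\lambda_k$ independent of $p$. The same holds for $A_0$. The sum of $p(A_n)$ over all these points is thus at most zero.

Consequently $p(A_n)>0$ at some $p$ with $\ord_py_n=0$. All homogeneous elements of $R_m$ are units at $p$, yet $p$ is a pole of $R$, by \eqref{eq:nonpole}. The valuation $\ord_p$ restricts on $\IC(y)$ to the order along a hypersurface in the torus. Since the logarithmic Jacobian of $\bar g$ with respect to $y$ is a unit at $p$, the map $(\bar g_1,\ldots,\bar g_n)$ is \'etale along the divisor $P$ of $\ord_p$. Also $\bar\omega_n=d\bar g_1\wedge\cdots\wedge d\bar g_n/\{\bar g_1,\ldots,\bar g_n\}$ is regular along $P$.

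Take a general line in $\IC^n$, and a component of its inverse image which meets $P$. On this curve, choose a form with simple poles at a point of $P$ and at a point over infinity. Both points are poles of $R$. Ohsawa's theorem, applied with the equations of the line, extends the form to $h\bar\omega_n$ with $h\in\cL_{n\delta+1}(Y)\subset R_m$. Then $h$ has a pole along $P$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:index}
There is a bounded $N$ such that $|G|\leq N$ at every point of $W$. The local toric models of $W$ are given by cones with bounded generators.
\end{corollary}

\begin{proof}
In Lemma \ref{lem:toric}, the character map $M\to\widehat G$ is surjective and kills the $\rho_i$, $i\in I$. The index in $M$ of the lattice they generate is at most $|\det(\ord_{F_j}\rho_i)|$, for any $|I|$ independent rays $F_j$ of $\sigma$. This is bounded by Theorem \ref{thm:mult}, and so are the rays in the coordinates $\rho_i$.
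\end{proof}

\section{Estimates for ample divisors}\label{sec:ample}

The least common multiple of the local indices of $W$ need not be bounded. We therefore adapt Koll\'ar's proof of effective basepoint freeness \cite{Kol}, letting the multiple depend on the point.

\begin{lemma}\label{lem:bpf}
Let $(V,\Delta)$ be a projective klt pair of dimension $n$. Let $A$ be an integral divisor such that $A$ and $A-K_V-\Delta$ are ample, and suppose that all local Cartier indices of $A$ are at most $N$. Then the members of the systems $|mA|$, $1\leq m\leq N_1:=(nN)^{O(n)}$, have no common point. In particular, $A\cdot\Gamma\geq1/NN_1$ for every curve $\Gamma$.
\end{lemma}

\begin{proof}
Let $S$ be a component of the common locus for $m\leq m_0$, where initially $m_0=0$ and $S=V$. We find a member not containing $S$, with $m\leq nNm_0+2+(n+2)N^{2n+1}$. Repeating this $n+1$ times gives the first assertion.

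Assume first that $S\neq V$. For divisible $l$, multiples of the given members span a subsystem of $|lA|$ whose base ideal, at the generic point of $S$, is primary and contained in $\fm^{l/Nm_0}$. The log canonical threshold of $\fm$ is at most $n$ \cite[18.22]{Flips}. So the usual tie-breaking gives a log resolution $f:\tilde V\to V$ and a relation
\[
K_{\tilde V}+F+\tilde\Delta+P\sim_\IQ cf^*A,\qquad c\leq nNm_0+2.
\]
Here $P$ is ample, $F$ is a prime divisor with image $S$, and $f_*\tilde\Delta\geq0$. Also $\tilde\Delta$ does not contain $F$, and has coefficients less than $1$ over the generic point of $S$.

Let $m\geq c$ be divisible by the index $\iota$ of $A$ at that generic point, and put $L_m=\lceil mf^*A-\tilde\Delta\rceil$. By Kawamata--Viehweg vanishing, $h^0(F,L_m)=\chi(F,L_m)$, and all sections lift to $\tilde V$. A nonzero section gives a member of $|mA|$ not containing $S$. Such sections exist for large divisible $m$, because $\lceil-\tilde\Delta\rceil$ is effective over the generic point of $S$.

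Each coefficient of $L_{\iota j}$ is a linear function of $j$ plus a function of period at most $N$. By Riemann--Roch, $\chi(F,L_{\iota j})$ is a combination of the functions $j^a\lambda^j$, where $a\leq n$ and $\lambda$ is a root of unity of order at most $N^n$. So it cannot vanish at $(n+1)N^{2n}$ consecutive integers, and we get the required $m$. If $S=V$, use the same count for $\chi(\tilde V,L_m)$, without $F$.

Finally, some member does not contain $\Gamma$. It meets $\Gamma$, with local intersection number at least $1/N$.
\end{proof}

\begin{lemma}\label{lem:explicit}
In \eqref{eq:Ak}, we can take all $c_k$ equal to a bounded integer, in such a way that $A_n\pm A_0$ and all $A_n\pm K_i$ are nef on $W$.
\end{lemma}

\begin{proof}
Put $c=2nNN_1+1$. Suppose that $A_{k-1}$ is integral, and that $A_{k-1}\pm A_0$ and $A_{k-1}\pm K_i$, $i<k$, are nef. Then $A_{k-1}$ dominates the divisor of the same name in Section \ref{sec:construction}, so $K_k+c'A_{k-1}$ is nef for $c'\gg0$. It suffices to prove that $K_k+cA_{k-1}$ is nef, since we can then take $c_k=2c+1$.

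Apply Lemma \ref{lem:mmp} to an ample divisor on $W$. Then $W^+\to W$ is a morphism. The difference between the two divisors $K_k$ is effective, exceptional and nef over $W$, and hence is zero. By Lemma \ref{lem:adapt}, the pullback of $A_{k-1}$ to $W^+$ is integral.

By Lemma \ref{lem:mmp}(4), we need only consider a $(K_k+A_0)$-negative extremal ray over $B$. It is spanned by a curve $\Gamma$ with $(K_k+A_0)\cdot\Gamma\geq-2n$, and $A_{k-1}\cdot\Gamma>0$. Add to $A_{k-1}$ the pullback of a sufficiently ample Cartier divisor from the contraction of the ray. Lemma \ref{lem:bpf} applies to the sum, and gives $A_{k-1}\cdot\Gamma\geq1/NN_1$, as required.
\end{proof}

Make this choice, and put $A=5A_n$, which is ample. Let $W'\to W$ be the normalized blowing-up of the product of the fractional ideals $\cO_W(B_i)$, where $B_i=K_{i-1}-K_i$. Write $\cO_W(B_i)\cO_{W'}=\cO_{W'}(T_i)$.

\begin{lemma}\label{lem:taut}
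There is a bounded $N_2$ such that each $T_i+N_2A$ is nef.
\end{lemma}

\begin{proof}
We drop the index $i$. By Lemma \ref{lem:bpf}, there are sections $\sigma_j\in H^0(d_jA)$, $d_j\leq N_1$, with no common zero. Their Koszul complex on $\bigoplus_{m\in\IZ}\cO_W(B+mA)$ is exact. For $m\geq1$, the divisor $B+mA-K_W-\Delta$ is ample, so $\cO_W(B+mA)$ has no higher cohomology. Hence $\bigoplus_m H^0(B+mA)$ is generated over $\IC[\sigma_j]$ in degrees at most $(n+1)N_1$.

Let $w\in W$, and suppose that $\sigma_0$ does not vanish at $w$. Any product of $d_0$ of the $\sigma_j$ has a nonempty subproduct of degree divisible by $d_0$. Near $w$, this subproduct is a regular function times a power of $\sigma_0$. So $\cO_W(B+ld_0A)$ is generated at $w$ by global sections, for some $l$ with $0\le ld_0\leq(n+1)N_1+N_1^2$.

Let $g$ be such a section. At any point of $W$, the divisor $(l+l')d_0A$ is Cartier for some $0\leq l'<N$. Therefore $g\sigma_0^N$ defines an effective divisor $\IQ$-linearly equivalent to $T+(l+N)d_0A$ on $W'$. Any given point over $w$ is missed by one of these divisors. The lemma follows.
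\end{proof}

The divisor $A':=\sum_i(T_i+N_2A)+NN_1A$ is ample on $W'$ and is supported on $D$. Since the $T_i$ are Cartier,
\begin{equation}\label{eq:gap}
A'\cdot\Gamma\geq1\quad\text{for every curve }\Gamma\subset W'.
\end{equation}

\section{Toric blowing up}\label{sec:toric}

The morphism $W'\to W$ is a torification in the sense of \cite{AdJ}, \cite{AKMW}. We include the argument in order to keep track of the cones.

\begin{lemma}\label{lem:torific}
The pair $(W',D)$ is a toroidal embedding without self-intersection. Each of its cones has bounded generators in some lattice basis.
\end{lemma}

\begin{proof}
Work in a chart from Lemma \ref{lem:toric}, with the divisors $u_j=0$ added to the boundary. Let $e_j$ be their rays. The sheaf $\cO_W(B_i)$ corresponds to the monomial ideal generated by the semi-invariants with the character of $\rho_i^{-1}$. Let $\nu_i$ be its order function. Locally, $W'$ is given by the coarsest subdivision on which the $\nu_i$ are linear. By Corollary \ref{cor:index}, these ideals have generators with bounded exponents. So the new rays are bounded, by Cramer's rule.

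Suppose that $u_j$ has the character of $\rho_i^{-1}$. Some monomial in $\sigma^\vee\cap M$ has the same character, so $\nu_i$ vanishes on all $e_l$. At a point where $u_j>\nu_i$, no monomial computing any $\nu_l$ involves $u_j$, since we could replace $u_j$ by a smaller monomial with the same character. Near that point, the subdivision is therefore invariant under translation by $e_j$. It follows that the integral function $u_j-\nu_i$ equals $1$ on $e_j$ and vanishes on every other ray. So $e_j$ splits off each cone containing it as a direct factor, and $u_j=0$ can be removed from the boundary.

The remaining rays of a chart are distinguished by the values of the $\rho_i$ and $\nu_i$. These are coefficients of global divisors, so there is no self-intersection.
\end{proof}

We use the correspondence between subdivisions and toroidal modifications \cite{KKMS}. Unimodular subdivisions with short generators are constructed in \cite{BvT}, \cite{vT}. We also need a small support function.

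\begin{lemma}\label{lem:subdiv}
There are a toroidal resolution $Z\to W'$, which preserves all regular cones, and an effective $\IQ$-divisor $\Psi$ on $Z$ with the following properties. The divisor $\Psi$ is supported on $D_Z$ and has bounded coefficients, and $-\Psi-\Theta$ is ample over $W'$ for every $\Theta$ supported on $D_Z$ with coefficients in $[-1,1]$.
\end{lemma}

\begin{proof}
We keep a marked lattice generator on each ray, initially the primitive one, and compute multiplicities of simplicial cones using these generators. We also keep a piecewise linear function $\psi\geq0$, initially zero, satisfying:
\begin{quote}
$(*)$ If two cones meet along a wall inside an original cone, then $\psi+\theta$ is strictly concave across the wall, whenever $\theta$ is linear on each of the two cones and $|\theta|\leq1$ on their generators.
\end{quote}

A \emph{stage} consists of star subdivisions with at most one centre in each cone. Let $\beta$ equal $1$ on the centres and $0$ on the old generators. Suppose that $C$ has two properties:
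\begin{enumerate}
\item[(i)] $C\beta$ satisfies $(*)$ at the walls inside an old cone;
\item[(ii)] a linear function bounded by $1$ on the generators of a new cone is bounded by $C$ on those of the old cone of the same dimension containing it.
\end{enumerate}
Then $C(C+1)\psi+C\beta$ satisfies $(*)$ after the stage.

First subdivide all non-simplicial cones at the sums of their generators, in order of decreasing dimension. This takes at most $n$ stages, each with bounded $C$, by Cramer's rule. The result is simplicial, with bounded $\psi$ and bounded maximal multiplicity $\mu$.

Every simplicial cone $\langle v_1,\ldots,v_r\rangle$ of multiplicity greater than $1$ contains a lattice point $\sum c_iv_i$ with
\[
c_i\in[1/4n,\,1-1/4n]\cup\{1\},\qquad\text{not all }c_i=1.
\]
To see this, take an element of prime order $p$ in the lattice modulo $\sum\IZ v_i$. For each nonzero coordinate, at most $(p-1)/2n$ of the nonzero multiples have that coordinate at distance less than $1/4n$ from $\IZ$. Choose a multiple avoiding all these sets, and represent zero coordinates by $1$.

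A \emph{round} subdivides all cones of multiplicity greater than $1$ at such points, in order of decreasing dimension. It has at most $n$ stages, and (i), (ii) hold with $C=4n^2$. So it multiplies the bound for $\psi$ by $n^{O(n)}$.

A new cone of full dimension in $\tau$ corresponds to a chain $\tau_0\subset\tau_1\subset\cdots\subset\tau$, each a facet of the next, where $\tau_0$ has multiplicity $1$ and $\tau_1$ does not. Its multiplicity is that of $\tau$ times the product, over $j\geq1$, of the coefficient in the centre of $\tau_j$ of the generator outside $\tau_{j-1}$. For $j=1$, this coefficient is not $1$, because $\tau_0$ has multiplicity $1$. So each round reduces the maximal multiplicity by a factor $1-1/4n$, until it equals $1$. After $O(n\log\mu)$ rounds, all cones are regular, and the bound for $\psi$ has grown by the bounded factor $\mu^{O(n^2\log n)}$.
\end{proof}

\section{Desingularization estimates}\label{sec:final}

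\begin{proof}[Proof of Theorem \ref{thm:tech}]
Let $\pi$ be the composite $Z\to W'\to W\to\IP^n$. Over $\IP^n\setminus\Sigma$, the $K_i$ are Cartier and $D$ is snc, so $\pi$ is an isomorphism there. Assertion (2) holds by construction.

A logarithmic derivation on $W$ preserves the sheaves $\cO_W(B_i)$. So it lifts to their blowing-up, and then to the normalization $W'$ \cite{Sei}, where it is tangent to $D$. It therefore lifts to a logarithmic vector field on the toroidal modification $Z$. Thus (3) follows from Lemma \ref{lem:stable}.

It remains to bound the degree. Choose a bounded integer $M$ exceeding all coefficients of $\Psi$ by at least $1$. Let $\Theta$ be the fractional part of $M(2n+1)A'-\Psi$, and put
\[
\Delta_Z=D_Z-(\Psi+\Theta)/M.
\]
The pair $(Z,\Delta_Z)$ is log canonical. Since $K_Z+D_Z$ is trivial over $W'$, the divisor $K_Z+\Delta_Z$ is ample over $W'$. By \eqref{eq:gap} and the bound $2n$ on lengths of extremal rays \cite{Fuj}, $K_Z+\Delta_Z+2nA'$ is nef. So
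\[
L:=M\bigl(K_Z+\Delta_Z+(2n+1)A'\bigr)
\]
is ample. It is integral, by the choice of $\Theta$.

Demailly's theorem \cite{Dem} states that $2K_Z+mL$ is very ample for $m=2+\binom{3n+1}{n}$. Put $L'=2K_Z+mL+H_0$. The divisors $K_Z+D_Z$, $K_i$ and $T_i$ push forward to divisors of degree zero on $\IP^n$, while $\pi_*A_0=(2e+1)H_0$ and $\Psi+\Theta\geq0$. So $\deg\pi_*L'$ is bounded. Since $h^0(Z,jL')\leq h^0(\IP^n,j\pi_*L')$ for all $j$,
\[
(L')^n\leq(\deg\pi_*L')^n\leq(2e)^{n^{O(1)}}.
\]
A general subsystem of $|L'|$ embeds $Z$ in $\IP^{2n+1}$, and $L'-H_0$ is nef.
\end{proof}

\begin{remark}
A bound is raised to a power depending on $n$ only a fixed number of times in the proof. In the inductions over the flag (Lemmas \ref{lem:coords} and \ref{lem:explicit}), each step multiplies the bound by a factor fixed in advance. This is why the dimension contributes a single exponential. The constant $C$ of Theorem \ref{thm:main} can be read off from the estimates; we have not tried to minimize it.
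\end{remark}

\end{document}
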